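\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
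\newcommand{\fP}{\mathfrak P}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Uniform bounds for ranks of abelian varieties in twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field $F$. We show that the average rank of the quadratic twists of $A$ of height at most $X$ is bounded in terms of $F$ and $g$ alone, as soon as $X$ exceeds a fixed power of the conductor of $A$. The same holds for every exponential moment of the rank, and hence for the number of rational points on twists of hyperelliptic curves. This uniformity gives access to twist families in which no torsion module is constant. If $A$ has multiplication by $\Z[\zeta_{2n}]$ and $n$ is not a power of $2$, we prove, with no further hypothesis, that a positive proportion of its twists by $2n$-th roots of unity, ordered by conductor, have rank at most $g^2$. Under irreducibility assumptions, the bound improves to $1$ or $0$. The proofs rest on a second descent which is insensitive to the size of the $2$-Selmer group.
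\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $F$, and write $N_A$ for the norm of its conductor. If $H\subset\Aut_{\bar F}A$ is a finite subgroup which is stable under $G_F=\Gal(\bar F/F)$, then each class $\xi\in H^1(F,H)$ determines a twist $A_\xi$. One expects most of the groups $A_\xi(F)$ to have small rank, however complicated the arithmetic of $A$ may be. In this paper we prove bounds of this kind which are uniform in $A$.

For $H=\{\pm1\}$, Smith proved that each fixed $A$ has bounded average rank \cite[Thm.\ 1.1]{Smi22}, after earlier work in special cases such as \cite{BKLS}. Koymans and Smith extended this to twists by values of a polynomial \cite[Thm.\ 1.4]{KS26}. In these theorems, both the bound and the height from which it applies depend on $A$ in an unspecified way. For elliptic curves over $\Q$ there are much finer asymptotic results \cite{Smi25,OAI}, again for one curve at a time.

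Far less is known when $H$ is cyclic of order divisible by two primes, since then the torsion modules of $A_\xi$ vary with $\xi$. Building on \cite{BES,BKLS}, Shnidman and Weiss bounded the average rank for $H=\mu_{2\cdot3^m}$, provided that $A[1-\zeta_{3^m}]$ is sufficiently reducible \cite{SW}. Their proof counts binary cubic forms, and so depends on both the prime $3$ and the reducibility. Our approach is to view an $H$-twist family as a union of quadratic twist families of growing conductor, which is possible once the quadratic case is understood uniformly.

\subsection{Mordell--Weil ranks}
For $d\in F^\times/F^{\times2}$, let $A_d$ be the quadratic twist, and let $h(d)$ be the product of the norms of the primes at which $d$ has odd valuation.

\begin{theorem}\label{thm:uniform}
Fix a number field $F$, an integer $g\geq1$ and a real number $t\geq1$. There are constants $B$ and $C$, depending only on $F$, $g$ and $t$, such that
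\[\avg_{h(d)\leq X}t^{\rk A_d(F)}\leq C\]
for every abelian variety $A/F$ of dimension $g$ and every $X\geq(2N_A)^B$.
\end{theorem}

In particular, the average rank is bounded in terms of $F$ and $g$. Another consequence is an analogue of Linnik's theorem: every $A$ has a twist of bounded rank with $h(d)\leq(2N_A)^B$. The classical route to such statements is the explicit formula \cite{Gol}, which requires the analytic continuation of the $L$-functions, the Riemann hypothesis and the Birch and Swinnerton-Dyer conjecture. Theorem \ref{thm:uniform} is unconditional.

Now let $\zeta$ be a root of unity of order $2n$. We say that $A$ has \emph{multiplication by $\Z[\zeta]$} if this ring is embedded in $\End_{\bar F}A$ as a $G_F$-stable subring containing the identity. We then take $H=\langle\zeta\rangle$. The Galois action on $H$ is arbitrary. For example, $H\simeq\mu_{2n}$ in the families of \cite{SW}, while a constant $H$ gives twists by characters of order dividing $2n$. We say that a set of twists has \emph{positive proportion} if it has positive lower density in $H^1(F,H)$, ordered by $N_{A_\xi}$.

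\begin{theorem}\label{thm:cyclo}
Let $A/F$ have dimension $g$ and multiplication by $\Z[\zeta]$, where $\zeta$ has order $2n$ and $n$ is not a power of $2$.
\begin{enumerate}
\item A positive proportion of the twists $A_\xi$ have rank at most $g^2$.
\item If $A[2]$ is absolutely irreducible under the group generated by $G_F$ and $\zeta$, then a positive proportion have rank at most $1$.
\item Suppose that $n$ is odd and that the endomorphism $\zeta$ is defined over $F$. If, for some prime $\lambda\mid2$ of $\Z[\zeta]$, the $G_F$-representation $A[\lambda]$ over $\Z[\zeta]/\lambda$ is absolutely irreducible, then a positive proportion have rank $0$.
\end{enumerate}
If $n$ is a power of $2$, then \textup{(i)} holds with a bound depending only on $F$ and $g$.
\end{theorem}

\begin{corollary}\label{cor:cm}\mbox{}
\begin{enumerate}
\item For every odd prime $p$, the Jacobian of $y^2=x^p+d$ has rank at most $1$ over $\Q$ for a positive proportion of $d\in\Q^\times/\Q^{\times2p}$.
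\item Let $n\geq3$ be odd, and let $A$ have complex multiplication by $\Z[\zeta_n]$, defined over $F$. Then a positive proportion of its twists by $2n$-th roots of unity have rank $0$.
\end{enumerate}
\end{corollary}

For the ordering by discriminant, we can bound the average over the entire family.

\begin{theorem}\label{thm:disc}
Let $n\geq1$, and let $A/F$ have multiplication by $\Z[\zeta]$, with $H\simeq\mu_{2n}$. Order the classes $d\in F^\times/F^{\times2n}$ by the norm of the discriminant of the algebra $F[x]/(x^{2n}-d)$. Then the limsup of the average rank of the corresponding twists is bounded in terms of $F$ and $\dim A$.
\end{theorem}

\subsection{Rational points}
Since Theorem \ref{thm:uniform} allows any $t$, it combines with the uniform Mordell--Lang theorem \cite{GGK,Kuh} to bound the average number of rational points. In \cite{SW}, the same combination is used to bound this number outside a set of twists of small density.

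\begin{theorem}\label{thm:points}
Fix $F$, $g$ and $D$. There are constants $B$ and $C$ such that
\[\avg_{h(d)\leq X}\#Z_d(F)\leq C\qquad\text{for all }X\geq(2N_A)^B\]
in each of the following cases, where $Z_d$ is the quadratic twist of $Z$.
\begin{enumerate}
\item $Z/F$ is a hyperelliptic curve of genus $g\geq2$, with Jacobian $A$.
\item $A/F$ is a polarized abelian variety of dimension $g$, and $Z\subset A$ is a geometrically irreducible closed subvariety of degree at most $D$, stable under $-1$, which contains no translate of a positive-dimensional abelian subvariety over $\bar F$.
\end{enumerate}
\end{theorem}

Case (ii) includes symmetric theta divisors on geometrically simple Jacobians.

\subsection{4-Selmer groups}
A first descent does not suffice for Theorem \ref{thm:uniform}. In general we only know that $\#\Sel_2(A)$ is at most a power of $N_A$, and twisting can shrink this group only by a bounded factor for each bad prime of $A$ or $A_d$. We work instead with
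\[W(A)=\mathrm{im}\big(\Sel_4(A)\xrightarrow{\ 2\ }\Sel_2(A)\big),\]
which contains $A(F)/2A(F)$. Let $w(A)$ be the minimum of $\#W(A')$ over all $A'$ which admit an $F$-isogeny to $A$ of $2$-power degree. Then $w(A)\geq2^{\rk A(F)}$.

\begin{theorem}\label{thm:selmer}
There are constants $B$ and $C$, depending only on $F$ and $g=\dim A$, such that $\avg_{h(d)\leq X}w(A_d)\leq C$ for all $X\geq(2N_A)^B$.
\end{theorem}

\subsection{Methods}
Fix the behaviour of $d$ at a set $S$ of places containing the bad ones. Up to a controlled error, the groups $W(A_d)$ then lie in one large Selmer group. We take one cocycle $a$ in this group at a time, and ask how often it lifts to $\Sel_4(A_d)$. A reciprocity law shows that lifting forces an ideal attached to $d$ into the kernel of a group $\Psi_a$ of quadratic characters of a field of \emph{bounded} degree. An upper bound sieve then saves a factor of $\#\Psi_a$, in a range which is polynomial in the conductor.

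It remains to show that there are at least as many characters as cocycles. This can fail when $A[2]$ is reducible. We show that it holds for the member of the isogeny class which maximizes the size of the $2$-Selmer group divided by a Selmer ratio. The size of the Selmer group then cancels out of the estimate.

Several ingredients come from earlier work. The reciprocity law is a form of the fact that the Cassels--Tate pairing varies under twisting according to a governing field. This is due to Smith \cite{Smi16}; see also \cite{Har,Mor}. Koymans and Smith used the pairing to control unbounded Selmer groups in a cubic twist family \cite{KS24}. Passing to an isogenous variety to control Tamagawa ratios is Smith's method of favored twists \cite{Smi22}; our choice differs in that it also involves the global Selmer group. Finally, we separate small and large primes in the manner of Erd\H{o}s and Shiu \cite{Shi}, as was done for first descents in \cite{KPS,KS26}.

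\subsection{Future directions}
In \cite{SW}, $\mu_{2n}$-twists are ordered by height, and for that ordering a typical twist contains only a bounded quadratic twist. Our results for $n>1$ use other orderings, so they do not imply those of \cite{SW}. We do not bound the average rank by height for general $A$, nor the average over the whole family ordered by conductor. The latter seems to require a version of Theorem \ref{thm:uniform} for $X=N_A^\epsilon$. Our argument needs more twists than Selmer classes, so it cannot reach this range without much better bounds on $\#\Sel_2(A)$.

\subsection{Outline}
Section \ref{sec:selmer} constructs the optimal member of an isogeny class, and Section \ref{sec:descent} carries out the second descent. In Section \ref{sec:quadratic}, we prove Theorems \ref{thm:selmer} and \ref{thm:uniform}. Section \ref{sec:prime} gives sharper bounds for twists by one prime. We use them in Section \ref{sec:cyclo}, where we prove Theorem \ref{thm:cyclo}, Corollary \ref{cor:cm} and Theorem \ref{thm:disc}. Section \ref{sec:points} deduces Theorem \ref{thm:points}.

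\section{Selmer groups and isogenies}\label{sec:selmer}

Unless stated otherwise, implied constants and the constants $B$ and $C$ depend only on $F$ and $g$, and ``bounded'' is meant in the same sense. The values of $B$ and $C$ may change from one statement to the next.

\subsection{Notation}
Fix a finite set $S_0$ of places of $F$ which contains the archimedean places, the primes above $2$ and the primes ramified over $\Q$, and for which the ring $\cO_{S_0}$ of $S_0$-integers is principal. For each prime $\fp\notin S_0$, fix a generator $\pi_\fp$ of $\fp\cO_{S_0}$, and put $\pi_\fd=\prod_{\fp\mid\fd}\pi_\fp$. Let $U$ be a set of representatives for $\cO_{S_0}^\times$ modulo squares. Every square class is then uniquely of the form $u\pi_\fd$, with $u\in U$ and $\fd$ squarefree and prime to $S_0$. We have $\Nm\fd\leq h(u\pi_\fd)\ll\Nm\fd$, so there are $\asymp X$ classes of height at most $X$.

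Let $S\supset S_0$ be a finite set of places outside which $A$ has good reduction. Let $Q_S$ be the product of the norms of its finite places, and let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$. Since $\cO_S$ is principal, the group $H^1(G_S,\mu_2)=\cO_S^\times/\cO_S^{\times2}$ has order $2^{\#S}$, and
\begin{equation}\label{eq:brauer}
H^2(G_S,\mu_2)\hookrightarrow\bigoplus_{v\in S}H^2(F_v,\mu_2).
\end{equation}
We identify $\mu_2$ with $\F_2$, and write $V^\vee=\Hom(V,\mu_2)$ for a Galois module $V$ killed by $2$.

\begin{lemma}\label{lem:crude}
Let $K/F$ be unramified outside $S$ and of bounded degree. Then the discriminant of $K$ is at most $Q_S^C$ in absolute value. There are at most $Q_S^C$ quadratic characters of $K$ unramified outside $S$, and their conductors have norm at most $Q_S^C$. If $d$ has odd valuation at $k$ primes outside $S$, then $\#\Sel_2(A_d)\leq Q_S^CC^k$.
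\end{lemma}

\begin{proof}
The exponent of the different at a prime is bounded in terms of the degree, which gives the bounds for discriminants and conductors. The number of characters is at most the class number of $K$ times $C^{\#S}$, and this is at most $Q_S^C$. Taking $K=F(A[2])$, we find that $\#H^1(G_S,A[2])\leq Q_S^C$. Each further ramified prime multiplies this bound by at most $\#A[2]$.
\end{proof}

\subsection{Local types}
For $d\in F^\times$, let $\chi_d\colon G_F\to\F_2$ be the character of $F(\sqrt d)$. We identify $A_d(\bar F)$ with $A(\bar F)$, with the action $\sigma*P=(-1)^{\chi_d(\sigma)}\sigma P$. Thus $A_d[2]=A[2]$ as Galois modules. A \emph{type} is an element $\tau=(\tau_v)$ of $\prod_{v\in S}F_v^\times/F_v^{\times2}$, and the type of $d$ is its image in this group.

Let $\phi\colon A'\to A$ be an isogeny of $2$-power degree. Its Selmer ratio of type $\tau$ is
\[c_\tau(\phi)=\prod_{v\in S}\frac{\#\coker\big(A'_{\tau_v}(F_v)\to A_{\tau_v}(F_v)\big)}{\#\ker\big(A'_{\tau_v}(F_v)\to A_{\tau_v}(F_v)\big)}.\]
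It is multiplicative under composition.

Suppose now that $A'[\phi]\subset A'[2]$. Let $\Sel_\tau(\phi)\subset H^1(G_S,A'[\phi])$ consist of the classes which lie in the Kummer image of $A_{\tau_v}(F_v)$ for each $v\in S$. Let $\Sel^*_\tau(\phi)\subset H^1(G_S,A'[\phi]^\vee)$ consist of the classes orthogonal to these Kummer images. The Greenberg--Wiles formula \cite[8.7.9]{NSW} states that
\begin{equation}\label{eq:GW}
\frac{\#\Sel_\tau(\phi)}{\#\Sel^*_\tau(\phi)}=c_\tau(\phi)\,\frac{\#H^0(F,A'[\phi])}{\#H^0(F,A'[\phi]^\vee)}.
\end{equation}
When $\phi$ is multiplication by $2$ on $A$, we write $\Sel_\tau(A)$ and $\Sel_\tau^*(A)$.

\begin{lemma}\label{lem:ratio}
The number $c_\tau(\phi)$ depends only on $\tau$, $A$ and $A'$. In particular, $c_\tau([2])=1$.
\end{lemma}

\begin{proof}
Fix non-zero invariant $g$-forms $\omega$ and $\omega'$ on $A$ and $A'$, and write $\phi^*\omega=\alpha\omega'$ with $\alpha\in F^\times$. After multiplication by $(\sqrt{\tau_v})^g$, these forms descend to the twists over $F_v$, where they define Haar measures. By change of variables, the factor of $c_\tau(\phi)$ at $v$ is
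\[|\alpha|_v^{-1}\vol A_{\tau_v}(F_v)/\vol A'_{\tau_v}(F_v).\]
For $v\notin S$, the map $\phi$ extends to an \'etale isogeny of abelian schemes, so $|\alpha|_v$ does not depend on $\phi$. By the product formula, neither does $\prod_{v\in S}|\alpha|_v$.
\end{proof}

\subsection{Optimal abelian varieties}

\begin{definition}
We say that $A$ is \emph{$\tau$-optimal} if $\#\Sel_\tau(A')\leq c_\tau(\phi)\,\#\Sel_\tau(A)$ for every isogeny $\phi\colon A'\to A$ of $2$-power degree.
\end{definition}

\begin{lemma}\label{lem:optimal}
For every $\tau$, there is an isogeny $A^\tau\to A$ of $2$-power degree such that $A^\tau$ is $\tau$-optimal.
\end{lemma}

\begin{proof}
The isogeny class of $A$ is finite \cite{Fal,Zar}. By Lemma \ref{lem:ratio}, the quantity $\#\Sel_\tau(A')/c_\tau(\phi)$ therefore takes only finitely many values as $\phi\colon A'\to A$ varies. By multiplicativity, any $A'$ at which it is largest is $\tau$-optimal.
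\end{proof}

Write $M=A[2]$, and let $M'\subset M$ be a $G_F$-submodule. Let $\nu\colon A\to A'=A/M'$ be the quotient map, and let $\phi\colon A'\to A$ satisfy $\phi\nu=[2]$. Then $\nu$ identifies $M/M'$ with $A'[\phi]$, and $\phi$ maps $A'[2]$ onto $M'$. Define
\[\cA(M')=\phi_*\Sel_\tau(A')\subset H^1(G_S,M),\qquad \cB(M')=\mathrm{im}\big(\Sel_\tau^*(A)\to H^1(G_S,M'^\vee)\big).\]
The first group will contain the classes that we wish to exclude, and the second will supply the obstructions.

\begin{proposition}\label{prop:balance}
If $A$ is $\tau$-optimal, then $\#\cA(M')\ll\#\cB(M')$ for every $M'$. If moreover $M$ has no trivial composition factor, then $\#\cA(M')\leq\#\cB(M')$.
\end{proposition}

\begin{proof}
The natural map $\Sel_\tau(\phi)\to\Sel_\tau(A')$ has kernel of order at most $\#H^0(F,M')$, and its image is killed by $\phi_*$. Hence
\[\#\cA(M')\leq\#H^0(F,M')\cdot\#\Sel_\tau(A')/\#\Sel_\tau(\phi).\]
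At each $v\in S$, the map $\nu_*$ sends the Kummer image for $[2]$ onto the Kummer image for $\phi$. So a class in $H^1(G_S,(M/M')^\vee)$ lies in $\Sel^*_\tau(\phi)$ if and only if its image in $H^1(G_S,M^\vee)$ lies in $\Sel^*_\tau(A)$. The kernel of $\Sel^*_\tau(A)\to\cB(M')$ is therefore a quotient of $\Sel_\tau^*(\phi)$, and
\[\#\cB(M')\geq\#\Sel^*_\tau(A)/\#\Sel^*_\tau(\phi).\]
Now apply \eqref{eq:GW} to $\phi$ and to $[2]$. Up to the orders of some groups $H^0$, we obtain
\[\frac{\#\cA(M')}{\#\cB(M')}\leq\frac{\#\Sel_\tau(A')}{c_\tau(\phi)\,\#\Sel_\tau(A)}\leq1.\]
The groups $H^0$ are bounded, and they vanish if $M$ has no trivial composition factor.
\end{proof}

\section{The second descent}\label{sec:descent}

In this section we fix $S$ and $\tau$, and all twisting parameters have type $\tau$. A \emph{Selmer cocycle for $d$} is a cocycle $x\colon G_F\to A_d[4]$ whose class lies in $\Sel_4(A_d)$. Then $2x$ is a cocycle with values in $M$, and its class lies in $W(A_d)$. If $\fp\notin S$ and $v_\fp(d)$ is even, then $x$ vanishes on the inertia groups above $\fp$.

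\begin{definition}
Let $\fP$ be a prime of $\bar F$, with decomposition group $D_\fP$. We say that $x$ is \emph{normalized at $\fP$} if there is an $m\in M$ with $x(\sigma)=\sigma m-m$ for all $\sigma\in D_\fP$.
\end{definition}

\subsection{Cocycles}

\begin{lemma}\label{lem:few}
Fix a submodule $M'\subset M$ and a finite set $T$ of primes outside $S$. Consider all $d$ and all Selmer cocycles $x$ for $d$ with the following properties: $2x$ takes values in $M'$, and for each $\fp\notin S\cup T$ with $v_\fp(d)$ odd, $x$ is normalized at some prime above $\fp$. Then $2x$ represents one of at most $(\#M)^{\#T}\#\cA(M')$ classes in $H^1(F,M)$.
\end{lemma}

\begin{proof}
Since $2x$ takes values in $\ker\nu$, the cocycle $\nu x$ takes values in $A'[2]$, and its class lies in $\Sel_2(A'_d)$. This class is locally trivial wherever $x$ is normalized, so it is unramified outside $S\cup T$. It therefore lies in the group obtained from $\Sel_\tau(A')$ by dropping the conditions at $T$. That group does not depend on $d$, and it contains $\Sel_\tau(A')$ with index at most $(\#M)^{\#T}$. Finally, $2x=\phi\nu x$.
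\end{proof}

\subsection{Characters}
Let $a\colon G_S\to M$ be a cocycle whose class lies in $\Sel_\tau(A)$. Define a $G_S$-module $E_a=\F_2\oplus M$ by
\[\sigma(t,m)=(t,\sigma m+t\,a(\sigma)).\]
It is the extension of $\F_2$ by $M$ with class $[a]$. The stabilizer of $(1,0)$ is $\{\sigma:a(\sigma)=0\}$. Its fixed field $K_a$ is unramified outside $S$ and has degree at most $\#M$ over $F$.

A class $\beta\in H^1(G_S,E_a^\vee)$ determines two others. Restriction to $M$ gives a class $b_\beta\in H^1(G_S,M^\vee)$. Restriction to $G_{K_a}$, followed by evaluation at $(1,0)$, gives a character $\psi_\beta\colon G_{K_a}\to\F_2$ unramified outside $S$. Put
\[\cH_a=\{\beta:b_\beta\in\Sel^*_\tau(A)\},\qquad\Psi_a=\{\psi_\beta:\beta\in\cH_a\}.\]

\begin{lemma}\label{lem:many}
Let $M'$ be the submodule spanned by the values of $a$. Then the natural map $\cH_a\to\cB(M')$ is surjective, and $\#\Psi_a\gg2^{\#S}\#\cB(M')$.
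\end{lemma}

\begin{proof}
The connecting map $H^1(G_S,M^\vee)\to H^2(G_S,\mu_2)$ of the sequence $0\to\mu_2\to E_a^\vee\to M^\vee\to0$ is the cup product with $[a]$. If $b\in\Sel_\tau^*(A)$, then $[a]\cup b$ vanishes at each $v\in S$, so it vanishes by \eqref{eq:brauer}. This proves the surjectivity.

Let $E'=\F_2\oplus M'$, which is the submodule of $E_a$ generated by $(1,0)$. Let $\cH'$ be the image of $\cH_a$ in $H^1(G_S,E'^\vee)$. It surjects onto $\cB(M')$. The kernel contains the image of $H^1(G_S,\mu_2)$, which has order at least $2^{\#S}/\#M$. Hence $\#\cH'\gg2^{\#S}\#\cB(M')$.

The permutation module on the orbit of $(1,0)$ surjects onto $E'$. Dually, $E'^\vee$ embeds in $\mathrm{Ind}_{K_a}^F\mu_2$, with bounded cokernel. By Shapiro's lemma, the map $H^1(F,E'^\vee)\to H^1(K_a,\mu_2)$ has bounded kernel. It sends $\cH'$ onto $\Psi_a$.
\end{proof}

\subsection{A reciprocity law}
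Suppose that $2x=a$, and that $x$ is normalized at a prime $\fP$ above $\fp\notin S$. Then $a$ vanishes on $D_\fP$, so the prime $\fq$ of $K_a$ below $\fP$ has the same norm as $\fp$. We write $\psi_\beta(\fq)$ for the value of $\psi_\beta$ on its Frobenius element.

\begin{proposition}\label{prop:reciprocity}
Let $x$ and $x'$ be Selmer cocycles for $d$ and $d'$, with $2x=2x'=a$, and let $\beta\in\cH_a$. Let $\Sigma$ be the set of primes outside $S$ at which at least one of $d,d'$ has odd valuation. Suppose that $\Sigma=\Sigma_0\sqcup\Sigma_1$, where:
\begin{enumerate}
\item $\beta$ is locally trivial at each $\fp\in\Sigma_0$;
\item at each $\fp\in\Sigma_1$, exactly one of $d,d'$ has odd valuation, and the corresponding cocycle is normalized at a prime $\fP$ above $\fp$.
\end{enumerate}
Then $\sum_{\fp\in\Sigma_1}\psi_\beta(\fq)=0$, where $\fq$ is the prime of $K_a$ below $\fP$.
\end{proposition}

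\begin{proof}
Put $\eta=\chi_d+\chi_{d'}$ and $c=x-x'$. The cochain $c$ takes values in $M$. The actions of $\sigma$ on $A_d[4]$ and $A_{d'}[4]$ differ by the sign $(-1)^{\eta(\sigma)}$, so subtracting the two cocycle identities gives
\[c(\sigma\rho)=c(\sigma)+\sigma c(\rho)+\eta(\sigma)\,\sigma a(\rho).\]
The pointwise product $\eta a$ satisfies
\[(\eta a)(\sigma\rho)=(\eta a)(\sigma)+\sigma(\eta a)(\rho)+\eta(\sigma)\,\sigma a(\rho)+\eta(\rho)a(\sigma).\]
Adding these identities shows that $z=(\eta,c+\eta a)$ is a cocycle with values in $E_a$. The local invariants of $[z]\cup\beta\in H^2(F,\mu_2)$ sum to zero. We compute them as elements of $\F_2$.

Let $v\in S$. Since $d$ and $d'$ have the same type, $\eta$ vanishes on the decomposition group, and there $z=(0,c)$. Both $x$ and $x'$ become coboundaries in $A_{\tau_v}(\bar F_v)$, so the class of $c$ lies in the Kummer image. As $b_\beta\in\Sel^*_\tau(A)$, the invariant is $0$.

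If $v\notin S\cup\Sigma$, then $z$ and $\beta$ are both unramified, so the invariant is $0$. It is also $0$ for $v\in\Sigma_0$.

Finally, let $\fp\in\Sigma_1$. Since $a$ vanishes on $D_\fP$, the decomposition $E_a=\F_2\oplus M$ is one of $D_\fP$-modules. In these coordinates, $z=(\eta,c)$ and $\beta=(\psi_\beta,b_\beta)$. Both $x$ and $x'$ vanish on inertia: one is normalized, and the other belongs to a twist with good reduction. Hence $[c]\cup b_\beta=0$. The character $\eta$ is ramified and $\psi_\beta$ is unramified, so $\eta\cup\psi_\beta$ has invariant $\psi_\beta(\fq)$.
\end{proof}

\section{The average rank is uniformly bounded in quadratic twist families}\label{sec:quadratic}

\subsection{A sieve estimate}
We need a Brun--Titchmarsh inequality for ideals with no small prime factors. The argument is standard, but we include it because the uniformity matters.

\begin{lemma}\label{lem:sieve}
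Let $K/F$ be unramified outside $S$ and of bounded degree, and put $k=[K:\Q]$. Let $\Psi$ be a group of quadratic characters of $K$ unramified outside $S$. Let $j\geq1$ and $Y\geq Q_S^B$. Then there are
\[\ll\frac{j^kY}{\#\Psi\,\log Y}\]
ideals of $K$ which are prime to $S$, have norm at most $Y$, have no prime factor of norm less than $Y^{1/j}$, and lie in the kernel of every $\psi\in\Psi$.
\end{lemma}

\begin{proof}
In this proof, regard each $\psi$ as a primitive Hecke character with values $\pm1$, extended by zero. Then $\sum_{\psi\in\Psi}\psi(\fn)\geq0$ for every ideal $\fn$, since this is the sum of a character over the subgroup of those $\psi$ which are unramified at $\fn$. Let $\kappa$ be the residue of $\zeta_K$ at $1$. Mellin inversion, the convexity bound and Lemma \ref{lem:crude} give
\begin{equation}\label{eq:mellin}
\sum_\fn\psi(\fn)e^{-\Nm\fn/Z}=\mathbf 1_{\psi=1}\,\kappa Z+O(Q_S^CZ^{1/2})\qquad(Z>0).
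\end{equation}

Put $z=Y^{1/(16j)}$ and $R=\sum_{\Nm\fa<z}1/\Nm\fa$. Selberg's weights $\lambda_\fd$ (see \cite[Ch.\ 6]{IK}) are supported on the $O(z^2)$ squarefree ideals of norm less than $z$. They satisfy $\lambda_{(1)}=1$, $|\lambda_\fd|\leq1$ and $\sum_{\fd,\fd'}\lambda_\fd\lambda_{\fd'}/\Nm[\fd,\fd']\leq1/R$. By \eqref{eq:mellin}, the number of ideals in question is
\[\ll\frac1{\#\Psi}\sum_{\psi\in\Psi}\sum_\fn\psi(\fn)\Big(\sum_{\fd\mid\fn}\lambda_\fd\Big)^2e^{-\Nm\fn/Y}\leq\frac{\kappa Y}{\#\Psi\,R}+O(Q_S^CY^{3/4}).\]
Since $\#\Psi\leq Q_S^C$, the error term is acceptable for large $B$. It remains to show that $\kappa\log Y\ll j^kR$.

Take $\psi=1$ in \eqref{eq:mellin}, and integrate against $dZ/Z^2$ over $[Y^{1/2},Y]$. This gives
\[\kappa\log Y\ll1+\sum_\fn\frac{e^{-\Nm\fn/Y}}{\Nm\fn}\ll\zeta_K(1+1/\log Y).\]
For $s>1$, we have $-\zeta_K'(s)/\zeta_K(s)\leq-k\,\zeta_\Q'(s)/\zeta_\Q(s)\leq k/(s-1)$. Hence $(s-1)^k\zeta_K(s)$ is non-decreasing. Taking $s=1+2k/\log z$, we get $\zeta_K(1+1/\log Y)\leq(32kj)^k\zeta_K(s)$. Moreover,
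\[\sum_{\Nm\fa\geq z}\Nm\fa^{-s}\leq\frac{-\zeta_K'(s)}{\log z}\leq\frac12\zeta_K(s),\]
so $\zeta_K(s)\leq2R$.
\end{proof}

\subsection{Twists with no small prime factors}
Call a squarefree ideal of $F$ \emph{$(Y,j)$-rough} if it is prime to $S_0$, has norm at most $Y$, and has no prime factor of norm less than $Y^{1/j}$. Such an ideal has at most $j$ prime factors.

\begin{proposition}\label{prop:pairs}
Let $A$ be $\tau$-optimal, let $j\geq1$, and let $Y\geq Q_S^B$. Fix $e\in F^\times$, and suppose that the set $T$ of primes outside $S$ at which $e$ has odd valuation has size at most $j$. Consider the pairs $(\fm,a)$ such that:
\begin{enumerate}
\item $\fm$ is $(Y,j)$-rough and prime to $S\cup T$, and $e\pi_\fm$ has type $\tau$;
\item $a\colon G_S\to M$ is a cocycle of the form $2x$, where $x$ is a Selmer cocycle for $e\pi_\fm$ which is normalized at some prime above each $\fp\mid\fm$.
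\end{enumerate}
The number of these pairs is at most $C^j2^{-\#S}\,Y/\log Y$.
\end{proposition}

\begin{proof}
Since $M$ has a bounded number of submodules, we may fix the span $M'$ of the values of $a$. Each cohomology class contains at most $\#M$ cocycles. So by Lemma \ref{lem:few}, at most $C^j\#\cA(M')$ cocycles $a$ occur.

Fix one of them, and fix a pair $(\fm_1,a)$. The class of $a$ lies in $\Sel_\tau(A)$. The classes $\beta\in\cH_a$ which are locally trivial at $T$ and at the primes dividing $\fm_1$ form a subgroup of index at most $C^j$. Let $\Psi$ be its image in $\Psi_a$. By Lemma \ref{lem:many},
\[\#\Psi\geq C^{-j}2^{\#S}\#\cB(M').\]

Now let $(\fm,a)$ be any pair. For each $\fp\mid\fm$, let $\fq$ be the prime of $K_a$ below a prime at which $x$ is normalized, and let $\fn$ be the product of these $\fq$. Then $\Nm_{K_a/F}\fn=\fm$. Let $\beta$ lie in the subgroup above. Apply Proposition \ref{prop:reciprocity} to $e\pi_\fm$ and $e\pi_{\fm_1}$, taking $\Sigma_1$ to be the set of primes which divide $\fm$ but not $\fm_1$. For the remaining primes of $\fm$, we have $\psi_\beta(\fq)=0$, because $\beta$ is locally trivial there. We conclude that $\fn$ lies in the kernel of every character in $\Psi$.

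By Lemma \ref{lem:sieve}, there are $\ll j^CY/(\#\Psi\log Y)$ possibilities for $\fn$, and hence for $\fm$. The number of pairs is therefore at most
\[C^j\,\frac{\#\cA(M')}{\#\cB(M')}\cdot\frac{Y}{2^{\#S}\log Y},\]
and Proposition \ref{prop:balance} completes the proof.
\end{proof}

\begin{proposition}\label{prop:rough}
Let $A$ be any abelian variety of dimension $g$ with good reduction outside $S$. Let $e_0\in\cO_S^\times$, $j\geq1$ and $Y\geq Q_S^B$. Then
\[\sum_\fb w(A_{e_0\pi_\fb})\leq C^j\frac Y{\log Y},\]
where $\fb$ runs over the $(Y,j)$-rough ideals of norm at least $Y^{1/4}$.
\end{proposition}

\begin{proof}
For each type $\tau$, fix $A^\tau$ as in Lemma \ref{lem:optimal}. Let $d=e_0\pi_\fb$ have type $\tau$, and put $M=A^\tau[2]$. Let $\fb'$ be the part of $\fb$ which is prime to $S$, so that $\Nm\fb'\geq Y^{1/4}/Q_S\geq Y^{1/5}$.

The classes in $\Sel_4(A^\tau_d)$ which are locally trivial at every $\fp\mid\fb'$ form a subgroup of index at most $C^j$. Its image in $W(A_d^\tau)$ therefore has at least $C^{-j}w(A_d)$ elements. Let $x$ represent a class in this subgroup. For each $\fp\mid\fb'$, choose a prime $\fP$ above $\fp$, and a point $y_\fp\in A^\tau[4]$ such that $x(\sigma)=\sigma*y_\fp-y_\fp$ on $D_\fP$.

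There are $4^g$ cosets of $M$ in $A^\tau[4]$. So for some $y\in A^\tau[4]$, the product $\fm$ of the primes with $y_\fp\in y+M$ has norm at least $Y^\theta$, where $\theta=1/(5\cdot4^g)$. After subtracting the coboundary of $y$, the cocycle $x$ is normalized above each $\fp\mid\fm$. The class of $a=2x$ is unramified outside $S$, so $a$ is a cocycle of $G_S$.

It follows that $w(A_d)$ is at most $C^j$ times the number of triples $(\fe,\fm,a)$ for which $\fb=\fe\fm$, $\Nm\fe\leq Y^{1-\theta}$, and $(\fm,a)$ is counted by Proposition \ref{prop:pairs} for the variety $A^\tau$, the element $e=e_0\pi_\fe$ and the bound $Y/\Nm\fe$. That proposition applies if $B$ is large, since $Y/\Nm\fe\geq Y^\theta$.

Now sum over $\fb$. The element $\pi_\fm$ is a unit at the places of $S\setminus S_0$, so for fixed $\fe$ only $O(2^{\#S})$ types occur. The total is thus at most
\[C^j\sum_\fe\frac{Y}{\Nm\fe\,\log Y}\leq C^j\frac Y{\log Y}\prod_{Y^{1/j}\leq\Nm\fp\leq Y}\Big(1+\frac1{\Nm\fp}\Big).\]
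By Mertens' theorem, the product is $O(j)$.
\end{proof}

\subsection{All twists}

\begin{proof}[Proof of Theorem $\ref{thm:selmer}$]
Let $S_A$ be the union of $S_0$ and the bad primes of $A$, so that $Q_{S_A}\ll N_A$. Fix $u\in U$. We must show that $\sum_{\Nm\fd\leq X}w(A_{u\pi_\fd})\ll X$. By Lemma \ref{lem:crude}, the ideals with $\Nm\fd\leq X^{1/2}$ contribute $O((2N_A)^CX^{2/3})$, which is acceptable.

Let $\delta\in(0,1/4)$ be a small constant. If $\Nm\fd>X^{1/2}$, list the prime factors of $\fd$ in order of increasing norm. Write $\fd=\fa\fb$, where $\fa$ is the longest initial product of norm at most $X^\delta$. Let $j\geq1$ be the integer such that the least norm of a prime factor of $\fb$ lies in $(X^{1/(j+1)},X^{1/j}]$, and put $y=X^{1/j}\geq2$. Then
\begin{equation}\label{eq:smooth}
\Nm\fa>X^\delta/y,\qquad\text{and every prime factor of $\fa$ has norm at most }y.
\end{equation}

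Fix $j$ and $\fa$. Let $S$ consist of $S_A$ and the primes dividing $\fa$, and put $Y=X/\Nm\fa$. Then $\fb$ is $(Y,j+1)$-rough, and $\Nm\fb\geq Y^{1/4}$. We have $Q_S\ll N_AX^\delta$ and $Y\geq X^{3/4}$. So if $\delta$ is small enough and the exponent $B$ in the theorem is large enough, then Proposition \ref{prop:rough} applies with $e_0=u\pi_\fa$. The sum over $\fb$ is thus at most $C^jX/(\Nm\fa\log X)$.

We sum over the ideals $\fa$ satisfying \eqref{eq:smooth} by Rankin's trick. For any $L>0$, taking $\alpha=L/\log y$ gives
\[\sum_\fa\frac1{\Nm\fa}\leq\Big(\frac y{X^\delta}\Big)^\alpha\prod_{\Nm\fp\leq y}(1+\Nm\fp^{\alpha-1})\ll_Le^{-L\delta j}\log X.\]
Here we used the bound $\Nm\fp^\alpha\leq1+e^L\log\Nm\fp/\log y$ and Mertens' estimates. If $L$ is chosen so that $e^{L\delta}\geq2C$, then the sum over $j$ converges, and the total is $O(X)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:uniform}$]
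Choose an integer $k\geq1$ with $2^k\geq t$, and apply Theorem \ref{thm:selmer} to $A^k$. Its conductor has norm $N_A^k$, and $w(A_d^k)\geq2^{k\rk A_d(F)}$.
\end{proof}

\section{Twists by a single prime}\label{sec:prime}

For the explicit bounds in Theorem \ref{thm:cyclo}, we repeat the argument in a setting where no constant factors are lost.

\begin{definition}
We say that $A$ has \emph{odd monodromy} if the image of $G_F$ in $\Aut(T_2A)$ has a normal cyclic subgroup $\langle\gamma\rangle$ of odd order, such that $\gamma$ fixes no non-zero vector.
\end{definition}

This property is invariant under isogeny. Since $\gamma$ has odd order, $\gamma-1$ is invertible on $T_2A$, and hence on every subquotient of $M$ or $M^\vee$.

\subsection{The Chebotarev density theorem}
By the Landau--Page theorem \cite[Ch.\ 14]{Dav}, there is an absolute constant $c_0>0$ with the following property. For each $Q\geq2$, at most one quadratic field of absolute discriminant at most $4Q$ has a zeta function which vanishes in $(1-c_0/\log4Q,1)$. We call this field \emph{$Q$-exceptional}. We say that $S$ is \emph{$Q$-regular} if $Q_S\leq Q$ and the $Q$-exceptional field, when it exists, is ramified at a rational prime which lies below no place of $S$.

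\begin{lemma}\label{lem:cheb}
Let $S$ be $Q$-regular. Let $F\subset K\subset\Omega$ be number fields, with $\Omega/F$ unramified outside $S$ and $[K:F]$ bounded. Suppose that $\Omega/K$ is Galois, and that its group $G$ has a central subgroup of bounded index which is killed by $2$. Let $\cC\subset G$ be a union of conjugacy classes, and let $Y\geq Q^B$. Then the number of primes of $K$ outside $S$, of norm at most $Y$ and with Frobenius in $\cC$, lies between $0.99$ and $1.01$ times $(\#\cC/\#G)\Li(Y)$.
\end{lemma}

\begin{proof}
We may assume that $\cC$ is a single class. Let $J$ be the abelian group generated by the central subgroup and an element of $\cC$. Its fixed field $K'$ has bounded degree $k$ over $\Q$. Let $\Delta$ be the product of $k^k$, the absolute discriminant of $K'$, and the largest norm of the conductor of a character of $J$. These characters have bounded order, so $\Delta\leq Q^C$ by Lemma \ref{lem:crude}.

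Thorner and Zaman \cite[Thm.\ 1.4]{TZ} prove that there are absolute constants $c_1,c_2>0$ such that, for $Y\geq\Delta^{c_1}$, the number of primes with Frobenius in $\cC$ is
\[\frac{\#\cC}{\#G}\big(\Li(Y)-\theta_1\Li(Y^{\beta_1})\big)\Big(1+O\big(e^{-c_2\log Y/\log\Delta}+e^{-\sqrt{c_2\log Y/k}}\big)\Big).\]
Here $|\theta_1|\leq1$, and the term involving $\beta_1$ occurs only if the $L$-function of a real character of $J$ has an exceptional real zero $\beta_1$.

Such a $\beta_1$ is a zero of the zeta function of an extension of $F$ of bounded degree, unramified outside $S$. By \cite[Lem.\ 8]{Sta}, a real zero of the zeta function of a field of degree $r$ and discriminant $D$ which is at least $1-1/(4\,r!\log|D|)$ is also a zero for a quadratic subfield. By regularity, no such subfield is $Q$-exceptional. In either case, $1-\beta_1\gg1/\log Q$. All the error terms are therefore small when $B$ is large. So is the contribution of the primes above $S$, since $\#G\leq Q^C$.
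\end{proof}

\subsection{The average size of $W$}
Let $F'$ be the field generated by the square roots of the $S$-units, and put $\Theta=\Gal(F'/F)$.

\begin{lemma}\label{lem:types}
For each $\theta\in\Theta$, there is a type $\tau$ with the following property. For every prime $\fp\notin S$ with Frobenius $\theta$, some element $d_\fp\in U\pi_\fp$ has type $\tau$.
\end{lemma}

\begin{proof}
Fix one such prime $\fp'$, and let $\tau$ be the type of $\pi_{\fp'}$. By Hilbert reciprocity, the type of $\pi_\fp\pi_{\fp'}$ is orthogonal to the image of $\cO_S^\times$ under the sum of the Hilbert symbols over $S$. By Poitou--Tate duality, this image is its own orthogonal complement. So $u\pi_\fp$ has type $\tau$ for some $u\in\cO_S^\times$. This $u$ has even valuation at the places of $S\setminus S_0$, so we may take it in $U$.
\end{proof}

Let $\cP_\theta(Y)$ be the set of primes $\fp\notin S$ of norm at most $Y$ which have Frobenius $\theta$ and satisfy $A[2](F_\fp)=0$. This set depends only on the isogeny class of $A$.

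Suppose that $A$ has odd monodromy. Put $L=F'(M)$ and $\Gamma=\Gal(L/F)\subset\Aut(M)\times\Theta$. Since $\gamma$ has odd order, $(\gamma,1)$ lies in $\Gamma$ and generates a normal subgroup. Hence
\begin{equation}\label{eq:vanish}
H^0(\Gamma,V)=H^1(\Gamma,V)=0\quad\text{for every subquotient $V$ of $M$ or $M^\vee$.}
\end{equation}
A class $[a]\in H^1(F,M)$ restricts to an equivariant homomorphism on $G_L$, so $a(G_L)$ is a submodule of $M$. Let $w_\fp(M')$ be the number of classes in $W(A_{d_\fp})$ with $a(G_L)=M'$. Let $s(M')$ be the number of $G_F$-invariant symmetric bilinear forms $M'\times M'\to\F_2$.

\begin{proposition}\label{prop:prime}
Let $\theta$ and $\tau$ be as in Lemma $\ref{lem:types}$. Suppose that $A$ is $\tau$-optimal and has odd monodromy, that $S$ is $Q$-regular, and that $Y\geq Q^B$. Then for every submodule $M'\subset M$,
\[\sum_{\fp\in\cP_\theta(Y)}w_\fp(M')\leq1.1\,s(M')\,\#\cP_\theta(Y).\]
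\end{proposition}

\begin{proof}
By \eqref{eq:vanish}, each class with $a(G_L)=M'$ has a representative $a$ with values in $M'$. Fix one for each class. Then $G_L$ acts transitively on $M'$ by the affine action $m\mapsto\sigma m+a(\sigma)$. In particular, $K_a$ and $L$ are linearly disjoint over $F$.

Suppose that $[a]\in W(A_{d_\fp})$ for some $\fp\in\cP_\theta(Y)$. We may choose a Selmer cocycle $x$ with $2x=a$. Since $A[2](F_\fp)=0$, the group $A_{d_\fp}(F_\fp)$ is divisible by $2$, so $x$ is locally trivial at $\fp$. Thus $[a]\in\Sel_\tau(A)$. A Frobenius element at $\fp$ has no eigenvalue $1$ on $M'$, so its affine action has a fixed point. By transitivity, there is a prime $\fP$ above $\fp$ such that $a$ vanishes on $D_\fP$. On this group, $x$ is the coboundary of a point $y\in A[4]$ such that $2y$ is fixed by $D_\fP$. Hence $2y=0$, and $x$ is normalized at $\fP$.

By Lemma \ref{lem:few} and Proposition \ref{prop:balance}, at most $\#\cB(M')$ classes $[a]$ occur as $\fp$ varies. It is therefore enough to show that each of them occurs for at most $1.1\,s(M')\,\#\cP_\theta(Y)/\#\cB(M')$ primes.

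Fix $a$. Let $\Omega$ be the compositum of $L$ and the extension of $K_a$ cut out by $\Psi_a$. We claim that
\begin{equation}\label{eq:degree}
[\Omega:LK_a]\geq\#\cB(M')/s(M').
\end{equation}
Suppose that $\beta\in\cH_a$ and that $\psi_\beta$ vanishes on $G_{LK_a}$. Choose a cocycle representing $\beta$. Let $\epsilon$ be its value at $(1,0)$, and let $b$ be its restriction to $M$. For $\sigma,\rho\in G_L$, the cocycle identity reads
\[\epsilon(\sigma\rho)=\epsilon(\sigma)+\epsilon(\rho)+\langle a(\sigma),b(\rho)\rangle.\]
The commutator of $\sigma$ and $\rho$ is killed by $a$ and $b$. It lies in $G_{LK_a}$, so it is also killed by $\epsilon$. It follows that $\epsilon(\sigma\rho)=\epsilon(\rho\sigma)$, and hence that the pairing $\langle a(\sigma),b(\rho)\rangle$ is symmetric.

This pairing therefore factors through an invariant symmetric form on $a(G_L)=M'$. The form determines the image of $\beta$ in $H^1(G_L,M'^\vee)$, and so, by \eqref{eq:vanish}, its image in $\cB(M')$. Thus the kernel of the map $\beta\mapsto\psi_\beta|_{G_{LK_a}}$ has image of order at most $s(M')$ in $\cB(M')$. Since $\cH_a\to\cB(M')$ is surjective by Lemma \ref{lem:many}, this proves \eqref{eq:degree}.

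Let $\cC\subset\Gamma$ be the set of Frobenius elements which defines $\cP_\theta$. If $[a]\in W(A_{d_\fp})$, let $\fq$ be the prime of $K_a$ below the prime $\fP$ found above. It has the same norm as $\fp$. By Proposition \ref{prop:reciprocity}, the values $\psi(\fq)$, for $\psi\in\Psi_a$, are the same for all such $\fp$. At most one element of $\Gal(\Omega/K_a)$ has these values and restricts to a given element of $\cC$. So the Frobenius of $\fq$ lies in a fixed union of conjugacy classes, of density at most $(\#\cC/\#\Gamma)/[\Omega:LK_a]$. The required bound follows from \eqref{eq:degree} and Lemma \ref{lem:cheb}, applied to $\Omega/K_a$ and to $L/F$.
\end{proof}

\subsection{Explicit rank bounds}

\begin{lemma}\label{lem:lagrangian}
If $A$ has odd monodromy, then $\sum_{M'\subset M}s(M')\leq1.76\cdot2^{g^2}$.
\end{lemma}

\begin{proof}
A subspace of $M$ together with a symmetric form on it is the same as a Lagrangian subspace of the symplectic space $M\oplus M^\vee$. So it suffices to count the Lagrangians which are stable under $\gamma$.

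The algebra $\F_2[\gamma]$ is a product of fields, which are permuted by the involution $\gamma\mapsto\gamma^{-1}$. Its orbits give an orthogonal decomposition of $M\oplus M^\vee$ into blocks, and the count is multiplicative over the blocks. Consider a block of dimension $4h$ over $\F_2$, with field $\F_q$, where $q=2^f$. Since $\gamma\neq1$ in this field, there are two cases.

In the first case, the block is a hermitian space of dimension $2m$ over $\F_q$, with $f\geq2$ and $h=mf/2$. The number of maximal isotropic subspaces is
\[\prod_{i=1}^m(q^{i-1/2}+1)\leq q^{m^2/2}\prod_{i\geq1}(1+2^{1-2i})\leq1.76\cdot2^{h^2}.\]
In the second case, the block is $V\oplus V^\vee$, where $V$ has dimension $m$ over $\F_q$, with $f\geq3$ and $h=mf/2$. The stable Lagrangians correspond to the subspaces of $V$, and there are at most $q^{m^2/2}\leq2^{h^2}$ of these.

The numbers $h$ are at least $1$ and sum to $g$. The lemma follows, since $1.76\cdot2^{h^2+h'^2}\leq2^{(h+h')^2}$ for $h,h'\geq1$.
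\end{proof}

\begin{corollary}\label{cor:prime}
Suppose that $A$ has odd monodromy, that $S$ is $Q$-regular, and that $Y\geq Q^B$. Then there are $\gg Y/\log Y$ primes $\fp\notin S$ of norm at most $Y$ such that $\rk A_{d_\fp}(F)\leq r$, where:
\begin{enumerate}
\item $r=g^2$ in general;
\item $r=1$ if $A[2]$ is absolutely irreducible;
\item $r=0$ if $\gamma$ generates a cyclotomic ring $\Z[\gamma]\subset\End_FA$, and $A[\lambda]$ is absolutely irreducible over $\F_q=\Z[\gamma]/\lambda$ for some prime $\lambda\mid2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The element $\gamma$ has no non-zero fixed vector in $A[2]$. So by Lemma \ref{lem:cheb}, the sets $\cP_\theta(Y)$ together contain $\gg Y/\log Y$ primes. It is enough to treat a fixed proportion of each of them. Having fixed $\theta$, we may replace $A$ by $A^\tau$. This preserves the hypotheses, since Galois-stable lattices are stable under $\gamma$, and their reductions have the same composition factors.

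By Proposition \ref{prop:prime}, the average of $2^{\rk A_{d_\fp}(F)}$ over $\cP_\theta(Y)$ is at most $1.1\sum_{M'}s(M')$. By Lemma \ref{lem:lagrangian}, this is less than $0.97\cdot2^{g^2+1}$, which proves (i). In case (ii), the sum is $s(0)+s(M)\leq3$, and $3.3<4$.

In case (iii), the module $M'=A[\lambda]$ is a direct summand of $M$. Since $\gamma$ lies in the image of $G_F$ and generates $\F_q$, this module is irreducible over $\F_2$, with endomorphism ring $\F_q$. Its invariant bilinear forms make up an $\F_q$-vector space of dimension at most $1$. If this space is non-zero, then transposition is semilinear for the non-trivial involution $\gamma\mapsto\gamma^{-1}$ of $\F_q$. Hence $s(M')\leq\sqrt q$.

If $A_{d_\fp}(F)$ has positive rank, then the $\lambda$-component of $A_{d_\fp}(F)/2A_{d_\fp}(F)$ has at least $q$ elements. By \eqref{eq:vanish}, this gives $w_\fp(M')\geq q-1$. As $q\geq4$, the proportion of such primes is at most $1.1\sqrt q/(q-1)<3/4$.
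\end{proof}

\section{Ranks in cyclotomic twist families}\label{sec:cyclo}

Let $A$ have multiplication by $\Z[\zeta]$, where $\zeta$ has order $2n$, and let $H=\langle\zeta\rangle$.

\subsection{Ordering by conductor}
In this subsection, implied constants may depend on $A$. Let $S_A\supset S_0$ be a finite set containing the bad primes of $A$ and the primes dividing $n$. Let $\rad(\xi)$ be the product of the norms of the primes outside $S_A$ at which $\xi\in H^1(F,H)$ is ramified. At each such prime, inertia acts tamely on $T_2A_\xi$ through a non-trivial subgroup of $H$, and so has no non-zero invariants. Hence
\begin{equation}\label{eq:conductor}
N_{A_\xi}\asymp\rad(\xi)^{2g}.
\end{equation}

After enlarging $S_A$, the map
\begin{equation}\label{eq:residue}
H^1(F,H)\to\bigoplus_{\fp\notin S_A}H^1(F_\fp,H)/H^1_{\mathrm{un}}(F_\fp,H)
\end{equation}
is surjective, with finite kernel. Indeed, by Poitou--Tate duality, it suffices that each class in $H^1(G_{S_A},\Hom(H,\mu_{2n}))$ which is trivial at the places of $S_A$ be locally trivial everywhere. This cohomology group is finite. So we can arrange this by adding, for each of its classes which is not everywhere locally trivial, a place at which it is non-trivial.

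Let $f(\fp)+1\leq2n$ be the order of the summand at $\fp$ in \eqref{eq:residue}, and put
\[P(X)=\prod_{\fp\notin S_A,\ \Nm\fp\leq X}\Big(1+\frac{f(\fp)}{\Nm\fp}\Big).\]
Fix a prime $\fp_0\notin S_A$ which splits completely in $F(H,\mu_{2n})$. Call $\xi$ \emph{full} if it maps an inertia group at $\fp_0$ onto $H$.

\begin{lemma}\label{lem:count}
Fix $\delta>0$, and let $X$ be large.
\begin{enumerate}
\item There are $O(XP(X)/\log X)$ classes $\xi$ with $\rad(\xi)\leq X$.
\item Let $\ell$ be a rational prime which lies below no place of $S_A\cup\{\fp_0\}$. Then $\sum_\xi1/\rad(\xi)\gg_\delta P(X)$, uniformly in $\ell$, where $\xi$ runs over the full classes with $\rad(\xi)\leq X^\delta$ which are unramified above $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $f$ multiplicatively to squarefree ideals prime to $S_A$. By \eqref{eq:residue}, the number of classes whose ramified primes outside $S_A$ are those dividing $\fa$ is a constant multiple of $f(\fa)$. Part (i) follows from the standard bound
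\[\sum_{\Nm\fa\leq X}f(\fa)\ll\frac X{\log X}\sum_{\Nm\fa\leq X}\frac{f(\fa)}{\Nm\fa}\]
for multiplicative functions \cite[Thm.\ III.3.5]{Ten}.

For (ii), consider the squarefree ideals $\fa$ which are prime to $S_A$, $\fp_0$ and $\ell$, and whose prime factors have norm at most $X^{\delta'}$. Give each the weight $f(\fa)/\Nm\fa$. By Mertens' estimates, the total weight is $\gg_{\delta'}P(X)$, and the weighted mean of $\log\Nm\fa$ is $O(\delta'\log X)$. So for small $\delta'$, at least half of the weight lies on ideals with $\Nm(\fp_0\fa)\leq X^\delta$. Each of these gives $\gg f(\fa)$ full classes.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:cyclo}$]
Let $\delta>0$ be small, let $X$ be large, and put $Q=Q_{S_A}X^\delta$. A fixed quadratic field is not $Q$-exceptional once $Q$ is large. So the $Q$-exceptional field, if it exists, is ramified at a prime $\ell$ which lies below no place of $S_A\cup\{\fp_0\}$. If it does not exist, choose any such $\ell$.

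Let $\xi$ be one of the classes in Lemma \ref{lem:count}(ii). Let $S$ consist of $S_A$ and the ramified primes of $\xi$, so that $S$ is $Q$-regular. Put $Y=X/\rad(\xi)$. Then $Y\geq Q^B$ if $\delta$ is small enough.

Since $\xi$ is full, the image of $G_F$ in $\Aut(T_2A_\xi)$ contains $H$. It is therefore the group generated by $H$ and the image of $G_F$ in $\Aut(T_2A)$. Suppose that $n$ is not a power of $2$, and let $\gamma\neq1$ generate the odd part of $H$. Then $\langle\gamma\rangle$ is normal in this group, and $\gamma-1$ is invertible in $\Q(\zeta)$. So $A_\xi$ has odd monodromy. In cases (ii) and (iii) of the theorem, $A_\xi$ satisfies the corresponding hypothesis of Corollary \ref{cor:prime}.

That corollary gives $\gg Y/\log Y$ primes $\fp$ with $X^\delta<\Nm\fp\leq Y$ for which some quadratic twist $(A_\xi)_{u\pi_\fp}$, with $u\in U$, satisfies the required rank bound. If $n$ is a power of $2$, we apply Proposition \ref{prop:rough} to $A_\xi$ instead, with $j=2$ and $e_0=1$. It shows that for at least half of the primes with $Y^{1/2}\leq\Nm\fp\leq Y$, the rank of $(A_\xi)_{\pi_\fp}$ is bounded in terms of $F$ and $g$.

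In either case, the twist obtained is $A_{\xi'}$, where $\xi'$ is the product of $\xi$ and the quadratic character of $u\pi_\fp$. We have $\rad(\xi')=\rad(\xi)\Nm\fp\leq X$. The class $\xi'$ determines $\fp$, which is its largest ramified prime, and then it determines $\xi$ up to $\#U$ choices. The number of classes $\xi'$ is therefore
\[\gg\sum_\xi\frac X{\rad(\xi)\log X}\gg\frac{XP(X)}{\log X}.\]
The right-hand side changes by a bounded factor when $X$ does. So the theorem follows from \eqref{eq:conductor} and Lemma \ref{lem:count}(i).
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:cm}$]
The Jacobian $J$ of $y^2=x^p+1$ has multiplication by $\Z[\zeta_p]$, and its $\mu_{2p}$-twists are the Jacobians of the curves $y^2=x^p+d$. The module $J[2]\otimes\bar\F_2$ is the sum of the $p-1$ non-trivial characters of $\mu_p$, and $G_\Q$ permutes these transitively. So Theorem \ref{thm:cyclo}(ii) applies. In part (ii) of the corollary, $A[\lambda]$ is one-dimensional over $\Z[\zeta_n]/\lambda$, so Theorem \ref{thm:cyclo}(iii) applies.
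\end{proof}

\subsection{Ordering by discriminant}

\begin{proof}[Proof of Theorem $\ref{thm:disc}$]
Since $[\Q(\zeta):\Q]\leq2g$, the integer $n$ is bounded in terms of $g$. Write each class as $d=b\,\pi_\fm^n$, where $\fm$ is the product of the primes $\fp\notin S_0$ with $v_\fp(d)\equiv n\pmod{2n}$. Let $\fb$ be the product of the primes $\fp\notin S_0$ with $v_\fp(d)\not\equiv0\pmod n$. If $\fb$ has $k$ prime factors, then there are $O((2n)^k)$ possibilities for $b$.

The exponent of the discriminant at a tame prime is $2n-\gcd(2n,v_\fp(d))$. This equals $n$ if $\fp\mid\fm$, and it is at least $4n/3$ if $\fp\mid\fb$. Taking $b=1$, we see that there are $\gg X^{1/n}$ classes whose discriminant has norm at most $X$. Moreover, each class of this kind satisfies
\[\Nm\fm\ll X^{1/n}\Nm\fb^{-4/3}.\]

The twist by $d$ is the quadratic twist by $\pi_\fm$ of the twist by $b$, and the latter has conductor of norm $O_A(\Nm\fb^{2g})$. Let $\delta$ be a small constant, and let $X$ be large in terms of $A$. If $\Nm\fb\leq X^\delta$, then Theorem \ref{thm:uniform} shows that the sum of the ranks over $\fm$ is $O(X^{1/n}\Nm\fb^{-4/3})$. The sum of this over $b$ is $O(X^{1/n})$, with a constant depending only on $F$ and $g$.

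There are $O(X^{1/n-\delta/4})$ classes with $\Nm\fb>X^\delta$. By Lemma \ref{lem:crude}, each has rank $O_A(\log X)$, so they contribute $o(X^{1/n})$.
\end{proof}

\section{Rational points on twists}\label{sec:points}

\begin{proof}[Proof of Theorem $\ref{thm:points}$]
In case (i), the hyperelliptic involution acts as $-1$ on $A$, so the Jacobian of $Z_d$ is $A_d$. By \cite[Thm.\ 4]{Kuh}, there is a constant $c$, depending only on $g$, such that $\#Z_d(F)\leq c^{1+\rk A_d(F)}$.

In case (ii), we use \cite[Thm.\ 1.1]{GGK}. It states that the intersection of $Z(\bar F)$ with a subgroup of $A(\bar F)$ of rank $r$ is covered by at most $c^{1+r}$ translates of abelian subvarieties contained in $Z$, where $c$ depends only on $g$ and $D$. By hypothesis, these translates are points. Taking the subgroup to be $A_d(F)$, we obtain the same bound for $\#Z_d(F)$. In both cases, the result follows from Theorem \ref{thm:uniform} with $t=c$.
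\end{proof}

\end{document}
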